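\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4}

\newcommand{\G}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\KL}{\operatorname{KL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Universality of random graphs near the expectation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{expectation threshold} $p_E(H)$ of a graph $H$ is the least $p$ at which every subgraph of $H$ has at least $1/2$ expected copies in $\G(n,p)$. First, we prove that for $q\ge p\log^{33}n$, the random graph $\G(n,q)$ w.h.p.\ contains \emph{all} graphs $H$ with $p_E(H)\le p$ and at most $n-n/\log n$ vertices simultaneously. No assumption is made on degrees or structure. This determines the universality threshold of every family of graphs of this order up to a polylogarithmic factor.

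Next, we prove the same for spanning graphs of maximum degree at most $\Delta=\Delta(n)$, provided that $q\ge\Delta^6p\log^{24}n$. For spanning graphs of maximum density $d$, this replaces the bound $\Delta^{12}n^{-1/(2d)}\log^3n$ of Ferber, Nenadov and Peter by $\Delta^7n^{-2/(d+1)}\log^{24}n$, where the exponent of $n$ is optimal.
\end{abstract}

\section{Introduction}

Given a family $\cH$ of graphs, a graph $G$ is called \emph{$\cH$-universal} if each member of $\cH$ is isomorphic to a subgraph of $G$. How large must $p$ be for the random graph $\G(n,p)$ to be $\cH$-universal with high probability (w.h.p.)? Certainly $p$ must be large enough for each member of $\cH$ separately. The difficulty is that $\cH$ may have $n^{\Omega(n)}$ members, and the question has usually been studied one family at a time.

Ferber, Nenadov and Peter \cite{FNP} considered the family $\cH(n,\Delta,d)$ of $n$-vertex graphs with maximum degree at most $\Delta=\Delta(n)$ and \emph{maximum density} at most $d$, the latter meaning that no subgraph has average degree above $d$. They proved universality for $p=\omega(\Delta^{12}n^{-1/(2d)}\log^3n)$. For spanning trees they obtained $p=\omega(\Delta^{12}n^{-1/2}\log^3n)$, improving on \cite{JKS} for small $\Delta$. When $\Delta$ is fixed, the threshold is now known for trees \cite{Mon,CLZ} and for graphs of maximum degree two \cite{FKL}. Bounds for general graphs of bounded degree were given in \cite{ACKRRS,DKRR,CFNS,FN}. Very recently, Campos, Morris, Morris and Riordan \cite{CMMR} showed that for fixed $\Delta$, $\lambda$ and $\varepsilon>0$, the graph $\G(n,n^{-1/\lambda+\varepsilon})$ w.h.p.\ contains all $n$-vertex graphs with maximum degree at most $\Delta$ and $2$-density at most $\lambda$.

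For a single graph there is a general answer. If $H$ has at most $n$ vertices, its \emph{expectation threshold} is
$$p_E(H)=\min\{p:\ \E[\text{number of copies of $F$ in }\G(n,p)]\ge1/2\text{ for all }F\subseteq H\}.$$
By Markov's inequality, $\G(n,p)$ can contain $H$ with probability $1/2$ only if $p\ge p_E(H)$. Kahn and Kalai \cite{KK} conjectured that $O(p_E(H)\log n)$ suffices. This was proved up to further logarithmic factors by Dubroff, Kahn and Park \cite{DKP}, and in full in the recent preprint \cite{OAI}. Our main result is that, at a polylogarithmic cost, all almost-spanning graphs that the first moment allows appear at the same time.

\begin{theorem}\label{main}
Let $p=p(n)$ and $q\ge p\log^{33}n$. Then w.h.p.\ $\G(n,q)$ contains every graph $H$ with $v(H)\le n-n/\log n$ and $p_E(H)\le p$.
\end{theorem}

Thus a family is hardly more difficult to embed than its most difficult member.

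\begin{corollary}\label{families}
Let $\cH$ be any family of graphs on at most $n-n/\log n$ vertices. If each $H\in\cH$ appears in $\G(n,p)$ with probability at least $1/2$, then $\G(n,p\log^{33}n)$ is w.h.p.\ $\cH$-universal.
\end{corollary}

Our second result treats spanning graphs. As in \cite{FNP}, we pay a fixed power of the maximum degree.

\begin{theorem}\label{spanning}
Let $p=p(n)$, let $\Delta=\Delta(n)\ge2$ be an integer and let $q\ge\Delta^6p\log^{24}n$. Then w.h.p.\ $\G(n,q)$ contains every graph $H$ with $v(H)\le n$, $\Delta(H)\le\Delta$ and $p_E(H)\le p$.
\end{theorem}

This determines the universality threshold of every family of spanning graphs up to a polylogarithmic factor if the degrees are polylogarithmic, and up to a factor $n^{o(1)}$ if they are $n^{o(1)}$. For concrete families it is convenient to use the \emph{$1$-density} $m_1(H)=\max e(F)/(v(F)-1)$, where $F$ ranges over the subgraphs of $H$ with at least two vertices.

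\begin{corollary}\label{density}
Let $m=m(n)\ge1$, $2\le\Delta=\Delta(n)\le n$ and $p=(\Delta/n)^{1/m}$. Among the graphs $H$ with $m_1(H)\le m$ and $\Delta(H)\le\Delta$, w.h.p.
\begin{enumerate}[(i)]
\item $\G(n,p\log^{33}n)$ contains all those with at most $n-n/\log n$ vertices, and
\item $\G(n,\Delta^6p\log^{24}n)$ contains all those with at most $n$ vertices.
\end{enumerate}
\end{corollary}

Members of $\cH(n,\Delta,d)$ have $m_1\le(d+1)/2$, so $q=\Delta^7n^{-2/(d+1)}\log^{24}n$ suffices for this family. For fixed $d\le\Delta$, a $K_{d+1}$-factor shows that the exponent of $n$ is optimal. For spanning trees we get $q=\Delta^7n^{-1}\log^{24}n$. Part (ii) also replaces the $2$-density in \cite{CMMR} by the $1$-density, as proposed there. For $d$-degenerate graphs we may take $m=d$. If $d$ is fixed and $\log n\le\Delta\le n/2$, then $K_{d,\Delta}$ shows that (i) is optimal in both $n$ and $\Delta$, apart from the logarithms.

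We start from the scheme of \cite{CMMR}. If an embedding problem fails with a probability too large for a union bound, then all its solutions are blocked by a light family of forbidden subgraphs. One handles the vertices on which this family concentrates with previously exposed edges, and all other vertices with the local lemma. The first step is supplied in \cite{CMMR} by a theorem of Campos and Cheng \cite{CC}, which is efficient only for failure probabilities close to $\exp(-qn^2)$. We use Lemma~\ref{cover} instead, a weak form of Conjecture~1.3 of \cite{CC}.

The main new idea is to treat the obstructed vertices as a smaller instance of the same problem. Embedding them can obstruct further vertices, so this smaller instance is revealed online. We show that greedily choosing cheapest embeddings does as well as an offline solution (Claim~\ref{online}). As a result, the losses over the $O(\log n)$ levels of the recursion add up instead of multiplying.

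We have not optimized the powers of $\log n$ and $\Delta$. We expect that Theorem~\ref{spanning} holds with no factor depending on $\Delta$, but we do not prove this.

\textbf{Notation.} Logarithms are natural, $n$ is sufficiently large, $V=[n]$ and
$$L=\lceil2\log n\rceil.$$
For $q\ge1$ we let $\G(n,q)=K_n$. A set of edges is viewed as a graph without isolated vertices. An \emph{embedding} is an injective homomorphism, and $\aut(F)$ is the number of automorphisms of $F$.

A \emph{rooted graph} is a graph $F$ whose vertices are split into a set $R$ of \emph{roots} and a set $Y$ of \emph{free} vertices, such that $R$ is independent and no root is isolated. Whenever we turn free vertices into roots or pass to a subgraph, we discard edges between roots and then isolated roots. An ordinary graph is a rooted graph with $R=\emptyset$.

We call $F$ \emph{placed} if $R\subseteq V$ and $Y\cap V=\emptyset$. A \emph{solution} of a placed $F$ in a graph $G$ on $V$ is an embedding of $F$ into $G$ that fixes every root. Given $A\subseteq Y$, an injection $\phi:A\to V\setminus R$ and $D\subseteq Y\setminus A$, we obtain the placed graph $F(\phi,D)$ from $F[R\cup A\cup D]$ by renaming each $y\in A$ as $\phi(y)$ and turning it into a root.

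\section{Preliminaries}

\subsection{Probabilistic Tools}

We use Janson's inequality in the following form (see \cite[Section 2.2]{JLR}).

\begin{lemma}\label{janson}
Let $\Gamma$ be a random subset of a finite set whose elements are chosen independently, and let $\mathcal J$ be a family of nonempty subsets. Let $\alpha=\sum_{E\in\mathcal J}\Pr[E\subseteq\Gamma]>0$, and let $\beta=\sum\Pr[E\cup E'\subseteq\Gamma]$, summed over ordered pairs of intersecting, possibly equal, members of $\mathcal J$. Then $\Gamma$ contains no member of $\mathcal J$ with probability at most $\exp(-\alpha^2/\beta)$.
\end{lemma}

The second tool is the local lemma for random injections of Lu and Sz\'ekely \cite{LS}. Let $F$ be a placed graph, let $X\subseteq V\setminus R$, and fix partitions $Y=Y_1\cup Y_2$ and $X=X_1\cup X_2$ with $|Y_i|\le|X_i|$. Parts may be empty. Let $\cU$ be a family of nonempty subsets of $E(K_n)$.

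A \emph{conflict} is a pair $(U,\psi)$, where $U\in\cU$ and $\psi$ is an embedding of $U$ into $F$ that fixes the vertices outside $X$ and maps $V(U)\cap X_i$ into $Y_i$. It \emph{involves} the vertices of $V(U)\cap X$ and their images. Its \emph{weight} is the product of one factor $\ee^2/|X_i|$ for each vertex of $V(U)\cap X_i$, $i=1,2$. The \emph{load} of a vertex of $X\cup Y$ is the total weight of the conflicts that involve it.

\begin{lemma}\label{lll}
If all loads are at most $1/4$, then there is an injection $\pi:Y\to X$ with $\pi(Y_i)\subseteq X_i$ such that the resulting copy of $F$ in $K_n$ contains no member of $\cU$.
\end{lemma}

\begin{proof}
Choose $\pi$ uniformly among the injections that respect the partitions. Say that $(U,\psi)$ \emph{occurs} if $\pi(\psi(x))=x$ for all $x\in V(U)\cap X$. It suffices to find $\pi$ for which no conflict occurs.

Fix a conflict $C=(U,\psi)$ of weight $\omega_C$, involving sets $X_C\subseteq X$ and $Y_C\subseteq Y$ of size $v\ge1$. Since $m(m-1)\cdots(m-u+1)\ge(m/\ee)^u$ for $u\le m$, it occurs with probability at most $\ee^{-v}\omega_C$. Call the other conflicts that involve a vertex of $X_C\cup Y_C$ its neighbors. They have total weight at most $v/2$, so the product of $1-\omega_{C'}$ over the neighbors $C'$ is at least $\ee^{-v}$.

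Let $\mathcal E$ be the event that no conflict from a given set of non-neighbors occurs. For each injection $\tau:Y_C\to X$ that respects the partitions, there is a permutation $g$ of $X$ which preserves both parts and satisfies $g=\tau\circ\psi$ on $X_C$ and $g(x)\in X_C\cup\{x\}$ elsewhere. The map $\pi\mapsto g\circ\pi$ injects $\{C\text{ occurs}\}\cap\mathcal E$ into $\{\pi|_{Y_C}=\tau\}\cap\mathcal E$. Summing over $\tau$ gives $\Pr[C\text{ occurs}\mid\mathcal E]\le\Pr[C\text{ occurs}]$. The lopsided local lemma \cite{ES,LS} now applies with the numbers $\omega_C$.
\end{proof}

\subsection{Graph-Theoretic Facts}

Call a graph $H$ on at most $n$ vertices \emph{$p$-sparse} if
\begin{equation}\label{sparse}
n^{v(F)}p^{e(F)}\ge\aut(F)\qquad\text{for every }F\subseteq H.
\end{equation}
Adding isolated vertices, up to a total of $n$ vertices, preserves this property. If $p<n^{-2}$ then $p$-sparse graphs have no edges, so we always assume that $p\ge n^{-2}$.

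\begin{observation}\label{obs}
If $p_E(H)\le p$, then $H$ is $2p$-sparse. If $v(H)\le n$, $m_1(H)\le m$ and $\Delta(H)\le\Delta\le n$, then $H$ is $(\Delta/n)^{1/m}$-sparse.
\end{observation}

\begin{proof}
The expected number of copies of $F$ is at most $n^{v(F)}p^{e(F)}/\aut(F)$, and \eqref{sparse} is trivial if $e(F)=0$. This gives the first statement. For the second, a subgraph $F$ with $c$ components has $\aut(F)\le n^c\Delta^{v(F)-c}$ and $e(F)\le m(v(F)-c)$.
\end{proof}

The next notions are variants of those of Spencer \cite{Sp}. For a rooted graph $F$, a set $A\subseteq Y$ and $0<\sigma\le1$, let $e_F(A)=e(F[R\cup A])$ and
$$\mu_\sigma(A)=n^{|A|}\sigma^{e_F(A)}.$$
The graph $F$ is \emph{$\sigma$-safe} if $\mu_\sigma(A)\ge1$ for all $A\subseteq Y$, and \emph{$\sigma$-rigid} if $\mu_\sigma(A)\ge\mu_\sigma(Y)$ for all $A\subseteq Y$. A set $A$ is \emph{$\sigma$-closed} if $\mu_\sigma(A')\ge\mu_\sigma(A)$ whenever $A\subseteq A'\subseteq Y$. Equivalently, turning $A$ into roots gives a $\sigma$-safe graph. Note that a $p$-sparse graph is $\sigma$-safe for all $\sigma\ge p$. Also, a $\sigma$-safe graph with $\sigma\le1/\ee$ has at most $L|Y|$ edges.

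\begin{lemma}\label{closure}
Let $F$ be $\sigma$-safe, where $\sigma\ge n^{-2}$, and let $\sigma'=\ee^\eta\sigma\le1$ with $\eta>0$. Every $S\subseteq Y$ lies in a $\sigma'$-closed set $\cl(S)$ with $\mu_{\sigma'}(\cl(S))\le\mu_{\sigma'}(S)$. Moreover, if $\mu_{\sigma'}(A)\le n^s$, then $|A|\le sL/\eta$.
\end{lemma}

\begin{proof}
Let $\cl(S)$ minimize $\mu_{\sigma'}$ among the supersets of $S$. Safety gives $e_F(A)\le|A|\log n/\log(1/\sigma)$, and hence
$$\log\mu_{\sigma'}(A)=|A|\log n-e_F(A)\big(\log(1/\sigma)-\eta\big)\ge\frac{\eta|A|\log n}{\log(1/\sigma)}\ge\frac{\eta|A|}2.$$
The second statement follows.
\end{proof}

The following two lemmas count rooted subgraphs of a sparse graph. In both, $H$ is $p$-sparse, $\ee p\le\sigma\le1$ and $\mu=\mu_\sigma$. An \emph{extension} is an embedding of $F$ into $H$ that agrees with a given injection $R\to V(H)$. Without roots, a bound like that of Lemma~\ref{count} is due to Dubroff, Kahn and Park \cite[Theorem 1.8]{DKP}, whose proof also decomposes $F$ and bounds sunflowers of its pieces.

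\begin{lemma}\label{rigid}
If $F$ is $\sigma$-rigid, then there are at most $L^{|Y|}$ extensions.
\end{lemma}

\begin{proof}
We use induction on $|Y|$, and may assume that $Y\ne\emptyset$ and that an extension exists. Let $J\subseteq H$ be the union of the images of all extensions. Build $J$ from the image of $R$ by adding these images one at a time. If $A$ is the set of free vertices whose images are already present, then we add $|Y\setminus A|$ vertices and at least $e(F)-e_F(A)$ edges. By rigidity, $n^{v(J)-|R|}\sigma^{e(J)}\le1$.

Together with \eqref{sparse}, this gives $e(J)\le|R|\log n$. Since $\mu(Y)\le\mu(\emptyset)=1$, the graph $F$ has an edge, so $R\neq\emptyset$. Hence the image of some root has degree at most $L$ in $J$, and a neighbor $y$ of this root has at most $L$ possible images. Turning $y$ into a root leaves a rigid graph, to which the induction hypothesis applies.
\end{proof}

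\begin{lemma}\label{count}
If $F$ is $\sigma$-safe, then there are at most $(L^2n)^{|Y|}\sigma^{e(F)}$ extensions.
\end{lemma}

\begin{proof}
We use induction on $|Y|$, the case $Y=\emptyset$ being trivial. Let $T$ minimize $\mu$ among the nonempty subsets of $Y$. Then $T$ is closed. If $T\ne Y$, apply the induction hypothesis to $F[R\cup T]$ and to $F$ with $T$ turned into roots, and multiply. So assume that $T=Y$. Then turning any one free vertex into a root leaves a rigid graph.

Take a maximal family of extensions with pairwise disjoint images of $Y$, and let $s$ be its size. The union of their images has at least $s!$ automorphisms, so \eqref{sparse} gives
$$(s/\ee)^s\le s!\le n^{|R|}\big(n^{|Y|}p^{e(F)}\big)^s.$$
If $s\ge L$, then $n^{|R|/s}\le\ee^{|R|}\le\ee^{e(F)}$, and thus $s\le\ee\mu(Y)$. As $\mu(Y)\ge1$, we have $s\le L\mu(Y)$ in either case. By maximality, every extension sends some free vertex to one of $s|Y|$ fixed vertices. By Lemma~\ref{rigid}, there are at most $s|Y|^2L^{|Y|-1}\le L^{2|Y|}\mu(Y)$ extensions.
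\end{proof}

\section{Covering and Partitioning Lemmas}

We begin with the lemma that turns a failure probability into a family of forbidden subgraphs. A \emph{down-set} is a family of sets that is closed under taking subsets.

\begin{lemma}\label{cover}
Let $0<q\le1$ and $t\ge L^3$, and let $\cB$ be a down-set of subsets of $E(K_n)$ with $\Pr[\G(n,q)\in\cB]\ge\ee^{-t}$. Then there is a family $\cU$ of nonempty subsets of $E(K_n)$ such that every graph outside $\cB$ contains a member of $\cU$, and
$$\sum_{U\in\cU}(q/L^4)^{e(U)}\le20t.$$
\end{lemma}

We shrink the relevant sets in rounds, with a switching argument in the manner of Park and Pham \cite{PP} and of Campos and Cheng \cite{CC}. Inequality \eqref{balance} below plays the part of the hard-core container lemma of Campos and Samotij \cite{CS}. Claim~\ref{small} is essentially Proposition~1.1 of \cite{CS}.

\begin{proof}[Proof of Lemma~\ref{cover}]
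Let $N=\binom n2$, so that $N+1\le\ee^L$, and put $s=q/(2L^3)$ and $r=q/L^4$. In this proof the weight of a family $\cU$ is $\sum_{U\in\cU}r^{|U|}$. For a nonempty down-set $\cD$, let $\tau_k(\cD)$ be the least weight of a family of nonempty sets such that every $E\notin\cD$ with $|E|\le k$ contains one of them. Let $I_1,I_2,\dots$ be independent copies of $\G(n,s)$, with law $\nu$, and put
$$t_M(\cD)=-\log\Pr[I_1\cup\dots\cup I_M\in\cD].$$

\begin{claim}\label{small}
If $M\ge L^3$, then $\tau_L(\cD)\le6t_M(\cD)$.
\end{claim}

\begin{proof}
The union of $I_1,\dots,I_M$ is distributed as $\G(n,q')$, where $q'\ge1-\ee^{-q/2}\ge q/3$. Assign numbers $a_E\ge0$ to the sets $E\notin\cD$ with $|E|\le L$, so as to maximize $\alpha=\sum a_E$ subject to
$$d(T):=\sum_{E\supseteq T}a_E\le(q'/L)^{|T|}\qquad\text{for all }T\ne\emptyset.$$
By maximality, each such $E$ contains a set $T$ for which equality holds. Since $r\le q'/L^2$, these sets $T$ have total weight at most
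$$\sum_{T\ne\emptyset}d(T)L^{-|T|}\le\alpha\big((1+1/L)^L-1\big)\le2\alpha.$$
Assume that $\alpha>0$. Add to each $E$ a private new element, present independently with probability $a_E(q')^{-|E|}\le1$. Apply Lemma~\ref{janson} to the enlarged sets. Their expected number is $\alpha$, and
$$\beta\le\alpha+\sum_Ea_E\sum_{\emptyset\ne T\subseteq E}d(T)(q')^{-|T|}\le3\alpha.$$
Hence $t_M(\cD)\ge\alpha/3$.
\end{proof}

\begin{claim}\label{shrink}
Let $M\ge2$, $k\ge L$ and $k'=k-\lceil k/L\rceil$. There are a nonempty down-set $\cD'$ and a number $w\ge0$ with
$$\tau_k(\cD)\le\tau_{k'}(\cD')+w\qquad\text{and}\qquad t_{M-1}(\cD')+w\le(1+L/M)t_M(\cD)+2.$$
\end{claim}

\begin{proof}
Write $u=t_M(\cD)$, and condition $(I_1,\dots,I_M)$ on the event that their union $I$ lies in $\cD$. The conditioned law has relative entropy $u$ with respect to $\nu^{\otimes M}$. By symmetry and superadditivity, the law of $I_1$ has relative entropy at most $u/M$ with respect to $\nu$.

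Among all random sets $P$, coupled with $(I_1,\dots,I_M)$ so that $I_1\subseteq P\subseteq I$, choose one that minimizes $\KL(\rho\|\nu)+\E|P|$. Here $\rho$ is the law of $P$ and $\KL$ denotes relative entropy. A minimizer exists by compactness. Let $Q=P\setminus I_1$. Comparison with the choice $P=I_1$ shows that $\E|Q|\le u/M$.

Consider an outcome $(I_1,\dots,I_M,P)$ of positive probability and a nonempty set $S\subseteq I\setminus P$. We may move mass from this outcome to the one in which $P$ is replaced by $P\cup S$. The derivative of the objective in this direction is
$$\log\frac{\rho(P\cup S)}{\nu(P\cup S)}-\log\frac{\rho(P)}{\nu(P)}+|S|,$$
read as $-\infty$ if $\rho(P\cup S)=0$. It must be nonnegative, so
\begin{equation}\label{balance}
\rho(P\cup S)\ge(s/\ee)^{|S|}\rho(P).
\end{equation}
For $P$ in the support of $\rho$, let $\cD_P$ consist of the sets $T$ such that $P\cup T\in\cD$ and \eqref{balance} holds for all $S\subseteq T\setminus P$. This is a nonempty down-set, and we have shown that $I_2\cup\dots\cup I_M\in\cD_P$ always holds.

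Consequently, the joint law $f$ of $(I_1,Q)$ satisfies $f(x,z)\le\ee^u\nu(x)\exp(-t_{M-1}(\cD_{x\cup z}))$ on its support. By Jensen's inequality and $\sum_zN^{-|z|}\le\ee$,
\begin{equation}\label{tbound}
\E\,t_{M-1}(\cD_P)\le u+\E|Q|\log N+\E\log\frac{\nu(I_1)N^{-|Q|}}{f(I_1,Q)}\le(1+L/M)u+1.
\end{equation}

Let $\cL_P$ be the family of sets $E\notin\cD$ with $|E|\le k$ all of whose subsets of size at most $k'$ lie in $\cD_P$. Let $w_P$ be its weight. Then $\tau_k(\cD)\le\tau_{k'}(\cD_P)+w_P$. In view of \eqref{tbound}, the claim follows by averaging once we show that $\E w_P\le1$.

Let $E\in\cL_P$. If $E^*\subseteq P\cup E$ and $E^*\notin\cD$, then $E^*\setminus P$ is a subset of $E$ that is not in $\cD_P$. Therefore
\begin{equation}\label{large}
|E^*\setminus P|>k'.
\end{equation}
In particular we can choose $S\subseteq E\setminus P$ with $|S|=k'$, and this set satisfies \eqref{balance}. Put $Z=P\cup S$ and $d=k-k'\le2k/L$.

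We count the pairs $(P,E)$ that give a fixed $Z$. There are at most $\ee^{Ld}$ choices for $E\setminus S$, and this set determines $P\cup E$. Fix a set $E^*\subseteq P\cup E$ with $E^*\notin\cD$ and $|E^*|\le k$, depending only on $P\cup E$. By \eqref{large} we have $|E\setminus E^*|\le d$, so there are at most $2^k\ee^{Ld}$ choices for $S$. These choices determine $P$ and $E$. Hence there are at most $\ee^{5k}$ pairs. Since $k'\ge k/2$ and $\ee r/s\le\ee^{-10}$, inequality \eqref{balance} yields
$$\E w_P\le\sum_Z\rho(Z)\,\ee^{5k}(\ee r/s)^{k'}\le1,$$
as required.
\end{proof}

Start with $\cD=\cB$, $k=N$ and $M=2L^3$, so that $t_M(\cD)\le t$. Apply Claim~\ref{shrink} repeatedly until $k<L$. This takes at most $L^2$ steps, so $M\ge L^3$ throughout. Let $T$ be the current value of $t_M(\cD)$ plus the sum of the numbers $w$ obtained so far. Each step replaces $T$ by at most $(1+L^{-2})T+2$, so in the end $T\le\ee(t+2L^2)$. Claim~\ref{small} now gives $\tau_N(\cB)\le6T\le20t$.
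\end{proof}

Next we split a sparse graph of maximum degree $\Delta\ge2$ into layers of growing size. This is needed only for Theorem~\ref{spanning}. Put $\sigma=L^7p\le1$ and $b_j=(4L\Delta)^{j-1}$, and let $k$ be the largest integer with $8b_k\le n$. For a graph $H$ and $0<s\le n$, let $D(s)$ be the set of vertices that lie in a connected subgraph $K\subseteq H$ with $n^{v(K)}\sigma^{e(K)}<s$.

\begin{lemma}\label{partition}
Let $H$ be a $p$-sparse graph on $n$ vertices with $\Delta(H)\le\Delta$. There are $\sigma$-closed sets $\emptyset=A_0\subseteq\dots\subseteq A_k=V(H)$ and sets $S_j\subseteq A_j\setminus A_{j-1}$ such that, for $1\le j\le k$:
\begin{enumerate}[(i)]
\item $|A_{j-1}|\le b_j$; moreover $|S_j|=b_j$ if $j<k$, and $S_k=\emptyset$;
\item no vertex of $A_{j-1}\cup S_j$ has a neighbor outside $A_j$;
\item $D(b_{j-1})\subseteq A_{j-1}$ and $S_j\cap D(n)=\emptyset$;
\item if a connected subgraph with $h$ edges has $i$ vertices in $S_j$, and either $i\ge2$ or the subgraph meets $A_{j-1}$, then $(n/b_j)^i\le(8\Delta)^{2h}$.
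\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $|D(s)|\le s/2$. A graph $K$ as in the definition of $D(s)$ has $h\ge1$ edges, and $L^{7h}<n$ by \eqref{sparse}. Thus $v(K)\le\min\{L,2h\}$. Label its vertices $1,\dots,v(K)$, starting from the vertex of $D(s)$ in question. There are at most $L^{2h}$ such labeled graphs with $h$ edges. By Lemma~\ref{count}, each has at most $(L^2n)^{v(K)}(\ee p)^h\le(\ee/L^3)^hs$ embeddings into $H$. Hence $|D(s)|\le s\sum_{h\ge1}(\ee/L)^h\le s/2$. In particular, $D(b_0)=\emptyset$.

Let $1\le j<k$ and suppose that $A_{j-1}$ is defined. Let $\ell\ge1$ be least with $8b_j\Delta^\ell>n$. Fewer than $2b_j$ balls of radius $\ell-1$ cover fewer than $4b_j\Delta^{\ell-1}\le n/2$ vertices. So we can greedily choose a set $S_j$ of $b_j$ vertices outside $D(n)$, at distance at least $\ell$ from each other and from $A_{j-1}$. For a subgraph as in (iv), walking around a spanning tree shows that $2h\ge i\ell$. As $n/b_j\le(8\Delta)^\ell$, this gives (iv).

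Finally, let $S$ consist of $A_{j-1}\cup S_j$, all neighbors of this set, and $D(b_j)$. Then $|S|\le4\Delta b_j$. By Lemma~\ref{closure}, $S$ lies in a $\sigma$-closed set $A_j$ of size at most $L|S|\le b_{j+1}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

By Observation~\ref{obs}, the following statement implies Theorem~\ref{main} and Corollary~\ref{density}(i).

\begin{theorem}\label{mainsparse}
If $p\le L^{-32}$, then w.h.p.\ $\G(n,L^{32}p)$ contains every $p$-sparse graph on at most $n-n/\log n$ vertices.
\end{theorem}

We prove it by induction for a wider class of embedding problems.

\begin{definition}
A \emph{task} is a placed graph $F$ for which there are a $p$-sparse graph $H$ and a homomorphism $\lambda:F\to H$ that is injective on $Y$, and also injective on $K\cup N_F(K)$ for the vertex set $K$ of each component of $F[Y]$.
\end{definition}

\begin{lemma}\label{taskcount}
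Let $F$ be a $\sigma$-safe task, where $\ee p\le\sigma\le1$, and let $U$ be a rooted graph with $v$ free vertices. At most $(L^2n)^v\sigma^{e(U)}$ embeddings of $U$ into $F$ fix the roots of $U$ and send roots to roots and free vertices to free vertices.
\end{lemma}

\begin{proof}
We can count separately for each component of the free part of $U$, taken with its adjacent roots, and multiply. So assume that the free part is connected. If such an embedding $\psi$ exists, then $U$ is $\sigma$-safe. The image of $\psi$ lies in one set $K\cup N_F(K)$, so $\lambda\circ\psi$ is an embedding into $H$ that agrees with $\lambda$ on the roots. It determines $\psi$, because $\lambda$ is injective on $Y$. Now apply Lemma~\ref{count}.
\end{proof}

In this section, let $k$ be the largest integer with $3^{k-2}\le n/L^6$, so that $k\le L$. Put $m_j=3^{j-1}$ for $0\le j<k$, and $m_k=n-n/\log n$. Then $m_j\le3L^6m_{j-1}$ for $1\le j\le k$. Fix a partition $V=V_1\cup\dots\cup V_k$ with $|V_j|=\lceil n/L^3\rceil$ for $j<k$, and write $V_{\le j}=V_1\cup\dots\cup V_j$. (Nenadov \cite{Nen} used a sequence of reserve sets of this kind for degenerate graphs.) A vertex of $V_j$ has \emph{cost} $1/m_j$, and $c(Z)$ denotes the total cost of a set $Z$. Finally, put
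$$\sigma_j=p\,\ee^{1+(k-j)/L}\in[\ee p,\ee^2p].$$

\begin{definition}\label{good}
A graph $G$ on $V$ is \emph{$j$-good} if the following holds. Let $F$ be a $\sigma_j$-safe task with at most $m_j$ free vertices. Let $Z\subseteq V_{\le j}$ contain $R\cap V_{\le j}$ and satisfy $c(Z)\le(k-j)k$. Then $F$ has a solution $\phi$ in $G$ with
$$\phi(Y)\subseteq V_{\le j}\setminus Z\qquad\text{and}\qquad c(\phi(Y))\le j.$$
\end{definition}

Every graph is $0$-good, since $m_0<1$. A $p$-sparse graph is a $\sigma_k$-safe task without roots, so a $k$-good graph contains all the graphs in Theorem~\ref{mainsparse}. The theorem therefore follows from $k$ applications of the next lemma, with independent graphs $W$.

\begin{lemma}\label{step}
Let $1\le j\le k$, let $G$ be $(j-1)$-good and let $W\sim\G(n,L^{31}p)$. Then $G\cup W$ is $j$-good with probability at least $1-1/n$.
\end{lemma}

\begin{proof}
A pair $(F,Z)$ as in Definition~\ref{good} has $e(F)\le Lm_j$ and $|Z|\le L^2m_j$. Up to renaming free vertices, there are thus at most $\exp(2L^3m_j)$ such pairs. Fix one, and let $\cB$ be the down-set of graphs $W'$ such that $G\cup W'$ has no solution of the required kind. It suffices to prove that $\Pr[W\in\cB]<\ee^{-t}$, where $t=L^4m_j$.

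Suppose not, and let $\cU$ be given by Lemma~\ref{cover}. We shall construct a graph outside $\cB$ that contains no member of $\cU$, which is a contradiction. Put $\theta=L^{13}p$. Then
\begin{equation}\label{w}
w:=\sum_{U\in\cU}e(U)\theta^{e(U)}\le\frac{2\theta}{L^{27}p}\cdot20t\le\frac{m_{j-1}}{L^3}.
\end{equation}
Call $x\in V$ \emph{bad} if $\sum_{U:\,x\in V(U)}\theta^{e(U)}>1/4$. There are at most $8w\le n/L^6$ bad vertices. Let $X$ be the set of vertices of $V_j\setminus Z$ that are not bad. If $j<k$, then $|X|\ge n/L^3-2n/L^4$. If $j=k$, then $Z=\emptyset$ and $|X|\ge n-3n/L^2$. In both cases $X$ contains no root of $F$, and
$$|X|\ge\max\{m_j,\,n/L^4\}.$$
We embed $F$ in two phases.

\textbf{Phase I.} We maintain a $\sigma_{j-1}$-closed set $A\subseteq Y$ and an injection $\phi:A\to V_{\le j-1}\setminus Z$ that gives a solution of $F[R\cup A]$ in $G$. Initially $A=\emptyset$. What remains to be embedded is $F(\phi,Y\setminus A)$. This graph is $\sigma_{j-1}$-safe, and it is a task, as we see by setting $\lambda(\phi(y))=\lambda(y)$ for $y\in A$.

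Conflicts and loads always refer to the current remaining task, the family $\cU$ and the set $X$, with $X_1=Y_1=\emptyset$. By Lemma~\ref{taskcount}, the conflicts with a given $U$ have total weight at most
\begin{equation}\label{perU}
(\ee^2L^4/n)^v(L^2n)^v\sigma_{j-1}^{e(U)}\le\theta^{e(U)},
\end{equation}
where $v=|V(U)\cap X|\le2e(U)$.

As long as some $y\in Y\setminus A$ has load greater than $1/4$, we make the following step. Let $A'=\cl(A\cup\{y\})$ be the $\sigma_{j-1}$-closed set given by Lemma~\ref{closure}. The \emph{request} of this step is $F(\phi,A'\setminus A)$. Among its solutions in $G$ that send the free vertices into $V_{\le j-1}\setminus(Z\cup\phi(A))$, choose one for which their images have the least total cost. Extend $\phi$ accordingly and replace $A$ by $A'$.

\begin{claim}\label{online}
Every step can be carried out, and $c(\phi(A))\le j-1$ throughout Phase~I.
\end{claim}

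\begin{proof}
Suppose that this holds for the first $i-1$ steps and that an $i$th step is called for. For $h\le i$, let $y_h$, $A^h$ and $F_h$ be the vertex $y$, the set $A'$ and the request of step $h$. Let $A^0=\emptyset$.

We first bound $i$. Fix $U\in\cU$ and consider the first moment at which it has a conflict. All vertices of $V(U)\setminus X$ are roots by then, and afterwards the set of free vertices only shrinks. Hence every later conflict with this $U$ is already a conflict at that moment. By \eqref{perU}, all the conflicts that ever arise have total weight at most $w$. A conflict that involves $y_h$ disappears in step $h$, so $i\le4w$.

Each step multiplies $\mu_{\sigma_{j-1}}(A)$ by at most $n$. Since $F$ is $\sigma_j$-safe, Lemma~\ref{closure} with $\eta=1/L$ and \eqref{w} give
$$|A^i|\le iL^2\le m_{j-1}.$$

Now regard all the requests as one offline problem. Let $F^*$ be the union of $F_1,\dots,F_i$, glued along common roots. Its set of free vertices is $A^i$. A vertex $y$ may appear in $F^*$ both as a free vertex and, under the name $\phi(y)$, as a root of later requests. No edge joins free vertices of different requests, and each request is $\sigma_{j-1}$-safe, so $F^*$ is $\sigma_{j-1}$-safe. Each component of its free part lies in a single request and, together with its neighbors, corresponds injectively to a subset of one set $K\cup N_F(K)$. Thus $F^*$ is a task, again with $\lambda(\phi(y))=\lambda(y)$.

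The set $Z^*=(Z\cap V_{\le j-1})\cup\phi(A^{i-1})$ contains the roots of $F^*$ in $V_{\le j-1}$, and
$$c(Z^*)\le(k-j)k+j-1\le(k-j+1)k.$$
As $G$ is $(j-1)$-good, $F^*$ has a solution $\phi^*$ in $G$ with $\phi^*(A^i)\subseteq V_{\le j-1}\setminus Z^*$ and $c(\phi^*(A^i))\le j-1$. For each $h\le i$, the restriction of $\phi^*$ to $F_h$ is one of the solutions available in step $h$. So step $i$ can be carried out. Moreover, each step chose a cheapest solution, so $c(\phi(A^i))\le c(\phi^*(A^i))\le j-1$.
\end{proof}

\textbf{Phase II.} When Phase I stops, all vertices of $Y\setminus A$ have load at most $1/4$. So do the vertices of $X$, by \eqref{perU} and because they are not bad. Lemma~\ref{lll} gives an injection $\pi:Y\setminus A\to X$ for which the resulting copy $W'$ of $F(\phi,Y\setminus A)$ contains no member of $\cU$. Together, $\phi$ and $\pi$ form a solution of $F$ in $G\cup W'$. It sends $Y$ into $V_{\le j}\setminus Z$ at cost at most $j-1+|Y|/m_j\le j$. Hence $W'\notin\cB$, which is the desired contradiction.
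\end{proof}

\section{Proof of Theorem~\ref{spanning}}

By Observation~\ref{obs}, the following statement implies Theorem~\ref{spanning} and Corollary~\ref{density}(ii).

\begin{theorem}\label{spansparse}
If $\Delta\ge2$ and $L^{23}\Delta^6p\le1$, then w.h.p.\ $\G(n,L^{23}\Delta^6p)$ contains every $p$-sparse graph $H$ on $n$ vertices with $\Delta(H)\le\Delta$.
\end{theorem}

Bad vertices can no longer be left unused. As in \cite{CMMR}, we cover them in advance by vertices of $H$ whose neighbors are all embedded too. This covering problem is what we solve recursively.

Let $\sigma$, $b_j$ and $k\le L$ be as in Lemma~\ref{partition}. For each $H$ in Theorem~\ref{spansparse}, fix sets $A_j$ and $S_j$ given by that lemma, and put $S_0=\emptyset$. Let $A_j^\circ$ be the set of vertices of $A_j$ with no neighbor outside $A_j$.

\begin{definition}
A graph $G$ on $V$ is \emph{$j$-covering} if, for every such $H$ and every $B\subseteq V$ with $|B|\le|S_j|$, there is an embedding $\phi$ of $H[A_j]$ into $G$ with $B\subseteq\phi(A_j^\circ)$.
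\end{definition}

Every graph is $0$-covering, and a $k$-covering graph contains every $H$. So Theorem~\ref{spansparse} follows from $k$ applications of the next lemma.

\begin{l0mmaplaceholder}
\end{l0mmaplaceholder}
\begin{lemma}
Let $1\le j\le k$, let $G$ be $(j-1)$-covering and let $W\sim\G(n,L^{22}\Delta^6p)$. Then $G\cup W$ is $j$-covering with probability at least $1-1/n$.
\end{lemma}

\begin{proof}
Whether the required embedding exists depends only on $B$ and on the isomorphism type of the pair $(H[A_j],A_j^\circ)$. Since $|A_j|\le8b_{j+1}$ and $e(H[A_j])\le L|A_j|$, there are $\exp(O(L^2b_{j+1}))$ cases. Fix one, together with a graph $H$ that realizes it. Let $\cB$ be the down-set of graphs $W'$ for which $G\cup W'$ has no such embedding. It suffices to prove that $\Pr[W\in\cB]<\ee^{-t}$, where $t=L^3b_{j+1}=16L^5\Delta^2b_{j-1}$.

Suppose not, and let $\cU$ be given by Lemma~\ref{cover}. Put $\theta=L^5\Delta^3\sigma=L^{12}\Delta^3p$. Then
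$$w:=\sum_{U\in\cU}e(U)(20\Delta\theta)^{e(U)}\le\frac{40\Delta\theta}{L^{18}\Delta^6p}\cdot20t\le\frac{b_{j-1}}8.$$
Call $x\in V$ \emph{bad} if $\sum_{U:\,x\in V(U)}(20\Delta\theta)^{e(U)}>1$. There are at most $\lfloor2w\rfloor\le|S_{j-1}|$ bad vertices. Hence there is an embedding $\phi$ of $H[A_{j-1}]$ into $G$ such that all bad vertices lie in $\phi(A_{j-1}^\circ)$.

We apply Lemma~\ref{lll} to $F=H(\phi,A_j\setminus A_{j-1})$ and $X=V\setminus\phi(A_{j-1})$. Let $Y_1=S_j$, and let $X_1\subseteq X$ be a set of size $|S_j|$ that contains $B\cap X$. Let $Y_2$ and $X_2$ consist of the remaining vertices. Then $|X_2|\ge|Y_2|$ and $|X_2|\ge n-2b_j\ge n/2$. So a vertex of $X_2$ contributes a factor of at most $15/n$ to the weight of a conflict, and a vertex of $X_1$ contributes at most $(15/n)(n/b_j)$.

Conflicts and their weights are defined for a component of $U\in\cU$ just as for $U$ itself. The weight of a conflict of $U$ is the product of the weights of its restrictions to the components.

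\begin{claim}\label{components}
Let $K$ be a component of some $U\in\cU$, with $h$ edges. The conflicts of $K$ have total weight at most $\theta^h$. If $V(K)\subseteq X$, then those that involve a given $y\in Y$ have total weight at most $\theta^h/b_{j-1}$.
\end{claim}

\begin{proof}
Let $v=|V(K)\cap X|\le h+1$ and $i=|V(K)\cap X_1|$. We may assume that $K$ has a conflict, whose image we view as a subgraph of $H$. Each conflict has weight at most
$$\omega=15^{2h}n^{-v}(n/b_j)^i.$$
Once the image of one vertex of $K$ is fixed, there are at most $\Delta^h$ conflicts. So at most $v\Delta^h\le(2\Delta)^h$ of them involve $y$.

\textbf{Case 1:} $V(K)\not\subseteq X$. Then $K$ contains a root, so it has at most $\Delta^h$ conflicts. Every edge of $K$ meets $X$ and $A_{j-1}$ is $\sigma$-closed, so $n^{-v}\le\sigma^h$. By Lemma~\ref{partition}(iv), the total weight is at most $\Delta^h(120\Delta)^{2h}\sigma^h\le\theta^h$.

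\textbf{Case 2:} $V(K)\subseteq X$ and $i\ge1$. Since $S_j\cap D(n)=\emptyset$, we have $n^{-v}\le\sigma^h/n$. By Lemma~\ref{partition}(iv), $(n/b_j)^{i-1}\le(8\Delta)^{2h}$. Hence $\omega\le(120\Delta)^{2h}\sigma^h/b_j$. There are at most $b_j\Delta^h$ conflicts, and both bounds follow.

\textbf{Case 3:} $V(K)\subseteq X_2$. By Lemma~\ref{count}, the total weight is at most $(L^2n)^v\sigma^h\omega\le(225L^4\sigma)^h\le\theta^h$. Since $Y\cap D(b_{j-1})=\emptyset$, we have $n^{-v}\le\sigma^h/b_{j-1}$. Therefore $(2\Delta)^h\omega\le\theta^h/b_{j-1}$.
\end{proof}

By the claim, the conflicts with a given $U$ have total weight at most $\theta^{e(U)}$. No vertex of $X$ is bad, so each has load at most $1/(20\Delta)$.

Now let $y\in Y$. In a conflict that involves $y$, consider the component of $U$ whose image contains $y$. By Claim~\ref{components}, the conflicts in which this component lies inside $X$ have total weight at most
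$$\sum_{U\in\cU}e(U)\theta^{e(U)}/b_{j-1}\le1/8.$$
In every other conflict the component contains a root $\phi(z)$, where $z$ is within distance $e(U)$ of $y$ in $H$. Since $z\notin A_{j-1}^\circ$, this root is not bad. For a given value $h=e(U)$ there are at most $2\Delta^h$ choices of $z$, and each contributes at most $(20\Delta)^{-h}$. These conflicts therefore have total weight at most $2\sum_{h\ge1}20^{-h}<1/8$.

Thus all loads are at most $1/4$. Lemma~\ref{lll} gives an injection $\pi$ for which the resulting copy $W'$ of $F$ contains no member of $\cU$, so that $W'\in\cB$. On the other hand, $\phi$ and $\pi$ together embed $H[A_j]$ into $G\cup W'$. As $\pi(S_j)=X_1$, the set $B$ lies in the image of $A_{j-1}\cup S_j$, and $A_{j-1}\cup S_j\subseteq A_j^\circ$ by Lemma~\ref{partition}(ii). Hence $W'\notin\cB$, a contradiction.
\end{proof}

% Typesetting note: delete the empty environment "l0mmaplaceholder" in Section 5 before compiling.
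\end{document}
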